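\documentclass[10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Go}{G^{\circ}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Universality and exact values of the corrections to scaling\\
in the two dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a form factor expansion for the two spin correlation of every
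$Z$-invariant Ising model, and deduce that each correction to scaling is a
linear differential operator applied to the Painlev\'e III scaling function.
On periodic lattices this determines the scaling part of the susceptibility to
all orders in terms of one family of lattice independent constants. In
particular we prove the expansions conjectured by Chan, Guttmann, Nickel and
Perk for the square, triangular and honeycomb lattices, and we identify their
constants $C_{6\pm}$ and $C_{10\pm}$.
\end{abstract}

\section{Introduction}

In 1976 Wu, McCoy, Tracy and Barouch \cite{WMTB} expanded the spin correlations
of the square lattice Ising model in multiple integrals. They showed that the
scaling limit is a Painlev\'e III function and computed from it the amplitudes
of the divergence $|T-T_c|^{-7/4}$ of the susceptibility. The integrals were
brought to product form by Palmer and Tracy \cite{PT}, Yamada \cite{Ya} and
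Nickel \cite{Ni}, and simpler ones were obtained for the row and the diagonal by
Lyberg and McCoy \cite{LM}.

What lies beyond the scaling limit has been learned mostly from series.
Aharony and Fisher \cite{AF} predicted the corrections which follow from
nonlinear scaling fields alone. Orrick, Nickel, Guttmann and Perk \cite{ONGP}
found that this prediction fails at relative order $\tau^4$, where $\tau$ is a
temperature variable vanishing at $T_c$. They were led to the form
\be
\chi\sim C_{0\pm}|\tau|^{-7/4}F_\pm(\tau)+B(\tau),\qquad
B(\tau)=\sum_{n\ge0}\ \sum_{0\le p\le\sqrt n}b_{p,n}\,\tau^n\log^p|\tau| ,
\label{form}
\ee
in which $F_\pm$ are power series and $B$ is the same on both sides of $T_c$.
Caselle, Hasenbusch, Pelissetto and Vicari \cite{CHPV} classified the irrelevant
operators which could be responsible. Chan, Guttmann, Nickel and Perk
\cite{CGNP} then analyzed the triangular and honeycomb lattices, and made a
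remarkable observation. Through order $\tau^{10}$, every coefficient of
$k^{-1/4}F_\pm$ on all three lattices (here $k$ is the elliptic modulus)
appeared to be a rational combination of $1$ and two constants,
\be
\begin{aligned}
C_{6+}&=0.1183225888\ldots,& C_{10+}&=0.0123440983\ldots,\\
C_{6-}&=4.5453065973\ldots,& C_{10-}&=0.4642077067\ldots .
\end{aligned}
\label{num}
\ee
They computed these constants to fifty digits or more but could not identify
them. They regarded them as evidence of a universality which extends beyond the
leading order.

In this paper we prove that this universality holds to all orders, on every
periodic lattice of Baxter's $Z$-invariant family \cite{Ba}, and we compute the
corrections exactly. The closest analytic results known to us are the theorem of
Chelkak, Izyurov and Mahfouf \cite{CIM} that the \emph{leading} term of the
correlations is universal on these lattices, and the work of Forrester, Perk,
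Trinh and Witte \cite{FPTW}, who characterized the first two corrections on the
diagonal of the square lattice by a differential equation.

Several of our tools come from earlier work. The extension of the form factor
expansion to general lattices rests on the quadratic identities of Perk and
Au-Yang \cite{Pe,AP}; a different formula for the same correlations is due to
Reyes Mart\'{\i}nez \cite{RM}. The scaling function with insertions of power sums
was studied by Babelon and Bernard \cite{BB}. The identities which remove these
insertions are loop equations of the kind used for $O(n)$ matrix models
\cite{Ko}. The division of the lattice sum into short and long distances follows
the numerical work of \cite{ONGP}.

The results are stated in Sec.~\ref{sum}. We derive the form factor expansion in
Sec.~\ref{ff}, and expand the correlations at large and at small separation in
Secs.~\ref{large} and \ref{small}. The two expansions are joined in
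Sec.~\ref{susc}. In Sec.~\ref{three} we evaluate the result on the three
lattices of \cite{CGNP}, and Sec.~\ref{dis} contains some closing remarks.

\section{Summary of Results}
\label{sum}

Consider a tiling of the complex plane by rhombi of unit side, with angles
bounded away from $0$ and $\pi$, and color its vertices alternately black and
white. The black vertices carry spins, and the two black corners of each rhombus
are joined by a bond. The temperature is measured by a modulus $k$, with $k<1$
for $T<T_c$ and $k>1$ for $T>T_c$. Let $\mathbf K,\mathbf K'$ be the complete
elliptic integrals of modulus $k_0=\min(k,1/k)$, and put
\be
\ell=\frac{2\pi\mathbf K}{\mathbf K'},\quad q=e^{-\ell},\quad
\kappa=\operatorname{sgn}(k-1)\sqrt q,\quad m=\frac{4\kappa}{1-\kappa^2},\quad
\tau=\tfrac12\big(k^{1/2}-k^{-1/2}\big),
\ee
\be
H(w)=\sqrt{k_0}\,\operatorname{sn}\Big(\frac{2\mathbf Kw}{\ell},k_0\Big)
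=\tanh\frac w2\ \prod_{n\ge1}
\frac{(1-q^ne^w)(1-q^ne^{-w})}{(1+q^ne^w)(1+q^ne^{-w})}.
\label{H}
\ee
A rhombus with angle $\phi$ at its black corners has the coupling $K$ given by
\be
\sinh 2K=k^{-1/2}s(\phi),\qquad s(\phi)=-\ii H(\ii\phi).
\ee
The isotropic square, triangular and honeycomb models are the cases
$\phi=\pi/2$, $\pi/3$, $2\pi/3$, and $k,\tau$ then agree with \cite{CGNP}.

Sums over $j$ always run over positive odd integers. From $H(\ell/2)=\sqrt{k_0}$
we get $\log k=8\sum_j\kappa^j/(j(1-\kappa^{2j}))$. Hence $k$, $\tau$ and the
couplings are analytic functions of $m$ near $m=0$, and $\tau/m\to1$. We put
$\eta=0$ for $T>T_c$ and $\eta=1$ for $T<T_c$. The label $\pm$ is the sign of
$T-T_c$ and is often omitted. The symbol $\sum_n'$ denotes a sum over odd $n$ for
$T>T_c$, and over even $n\ge2$ for $T<T_c$.

Any two spins $\xi,\xi'$ are joined by a path of rhombus sides
$e^{\ii\alpha_1},\dots,e^{\ii\alpha_{2N}}$ which lie in an open half plane
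\cite{BMS}. Their correlation in the infinite lattice is a function
$g_k(\alpha_1,\dots,\alpha_{2N})$ of the differences of these angles \cite{Ba}.

\st{Theorem 1} \emph{If $k\ne1$ and all $|\alpha_l|<\pi/2$, then}
\be
g_k=|1-k^2|^{1/4}\Big\{\eta+{\sum_n}'\frac1{n!}\int_{[-\ell/2,\ell/2]^n}
\prod_{i<i'}H(w_i-w_{i'})^2\prod_{i=1}^n\Big(\frac{H'(0)\,dw_i}{\pi}
\prod_{l=1}^{2N}H\big(w_i+\tfrac\ell2+\ii\alpha_l\big)\Big)\Big\}.
\label{thm1}
\ee
In particular the spontaneous magnetization is given by
$\mathcal M^2=\eta|1-k^2|^{1/4}$.

The Painlev\'e III scaling function of \cite{WMTB} is $G=\eta+\Go$, where
\be
\Go(x)={\sum_n}'\frac1{n!}\int_{\mathbb R^n}\Delta(w)\prod_{i=1}^n
e^{-x\cosh w_i}\frac{dw_i}{2\pi},\qquad
\Delta(w)=\prod_{i<i'}\tanh^2\frac{w_i-w_{i'}}2 .
\ee
For a given pair of spins let
\be
\zeta_j=\frac{|m|}2\sum_{l=1}^{2N}e^{\ii j\alpha_l},\qquad
a=\zeta_1,\quad b=\bar a,\quad r=|\xi'-\xi|,\quad x=|m|r=2\sqrt{ab}.
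\ee
We introduce indeterminates $P_{\pm1},P_{\pm3},\dots$ and define
\be
\rho_j=\frac{q^{(j-1)/2}(1-q)}{j(1-q^j)},\qquad
\gamma_j=\frac{4q^j}{j(1-q^j)},\qquad
E=-\sum_{j\ge3}\rho_j(\zeta_jP_j+\bar\zeta_jP_{-j})-\sum_j\gamma_jP_jP_{-j}.
\label{E}
\ee
At fixed $\zeta_j$ we expand $e^E=\sum_lq^le_l$. In Sec.~\ref{large} we attach to
each polynomial $f$ in the $P$'s a differential operator $D_f$ in $a,b$. It
depends linearly on $f$, and for a monomial its coefficients lie in
$\mathbb Q[a^{\pm1},b^{\pm1}]$. The first few are $D_1=1$, $D_{P_1}=-\partial_a$
and $D_{P_3}=a^{-1}(2\partial_a^2-b\partial_a)$. In $D_{e_l}$ the numbers
$\zeta_j,\bar\zeta_j$ stand to the left of all derivatives.

\st{Theorem 2} \emph{Fix $\delta>0$ and $L\ge1$. Uniformly for $0<q\le1/2$,
$N\ge1$ and angles lying in an interval of length $\pi-\delta$,}
\be
g_k=|1-k^2|^{1/4}\Big\{\eta+\sum_{l<L}q^lD_{e_l}\Go
+O\big(r^{-2L}x^{-1}e^{-cx}\big)\Big\},\qquad c=c(\delta)>0.
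\label{thm2}
\ee

Now let the tiling be periodic, with $\varrho$ spins per unit area. For a real
periodic weight $\epsilon$ we consider
\be
\chi=\operatorname*{average}_{\xi}\ \sum_{\xi'}\epsilon(\xi)\epsilon(\xi')
\big(\langle\sigma_\xi\sigma_{\xi'}\rangle-\mathcal M^2\big).
\ee
The choice $\epsilon=1$ gives the reduced susceptibility, and alternating signs
give that of the antiferromagnet. For odd $j$ the sum of $e^{\ii j\alpha}$ along
a path depends only on its ends. By periodicity it equals
$z_j(\xi')-z_j(\xi)$, where
\be
z_j(\xi)=A_j\xi+A_j'\bar\xi+p_j(\xi)
\label{z}
\ee
and $p_j$ is periodic. Let $E_0$ be (\ref{E}) with $\zeta_j=A_ja+A_j'b$, and let
\be
W(P)=\operatorname*{average}_{\xi}\ \epsilon(\xi)\exp\Big(-\sum_{j\ge3}c_j
\big(p_j(\xi)P_j+\overline{p_j(\xi)}P_{-j}\big)\Big),\qquad
c_j=\frac{2q^{j/2}}{j(1-q^j)} .
\ee
Finally we define a linear functional $\Lambda$ and moments $M_n$ by
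\be
\Lambda_\nu[a^ib^{i'}f]=\int(ab)^\nu a^ib^{i'}\,D_f\Go\,d^2x,\qquad
\Lambda=\Lambda_0,\qquad
M_n=\int_0^\infty x^{1-2n}\Go(x)\,dx\quad(n\ne1).
\label{Lam}
\ee
Here $d^2x$ is the area element of the plane of $2a$, and the integrals are
defined by analytic continuation in $\nu$ and in $n$. Note that
$\Lambda[1]=2\pi M_0>0$.

\st{Theorem 3} \emph{On every periodic $Z$-invariant lattice $\chi$ has an
asymptotic expansion of the form (\ref{form}) as $\tau\to0^\pm$, with
$C_{0\pm}=2\sqrt2\,\pi\varrho M_0$ and}
\be
F_\pm=k^{1/4}(1+\tau^2)^{1/8}\,\frac{\tau^2}{m^2}\ \cS(q),\qquad
\cS(q)=\frac{\Lambda\big[W(P)W(-P)e^{E_0}\big]}{\Lambda[1]} .
\label{thm3}
\ee
\emph{The coefficient of $q^l$ in the formal power series $\cS$ is a linear
combination, with coefficients that are the same above and below $T_c$, of the
lattice independent constants}
\be
U_{\lambda\lambda'}=
\Lambda\big[P_{\lambda_1}P_{\lambda_2}\cdots P_{-\lambda_1'}P_{-\lambda_2'}\cdots\big]
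\big/\Lambda[1],\qquad |\lambda|=|\lambda'|\le l,
\label{U}
\ee
\emph{where $\lambda,\lambda'$ are partitions (possibly empty) into odd parts
$\ge3$. Each $U_{\lambda\lambda'}$ is a rational linear combination of $1$,
$\eta/M_0$ and the ratios $M_n/M_0$ with $2\le n\le|\lambda|$.}

\medskip
Thus no lattice can distinguish the two sides of $T_c$ in $F_\pm$ before order
$\tau^6$. For $\epsilon=1$ we find on every lattice
\be
k^{-1/4}F_\pm=1+\frac{\tau^2}2-\frac{63+|A_3|^2+|A_3'|^2}{768}\,\tau^4+O(\tau^6).
\label{four}
\ee

\st{Theorem 4} \emph{Define}
\be
C_{6\pm}=\frac{128M_3-8M_2+\eta}{576\,M_0},\qquad
C_{10\pm}=\frac{3C_{6\pm}}{32}
+\frac{393216M_5-24576M_4+896M_3-24M_2+\eta}{81920\,M_0}.
\label{C}
\ee
\emph{Then, up to $O(\tau^{12})$, the square and triangular ferromagnets and the
honeycomb antiferromagnet have}
\begin{align}
k^{-1/4}F^{\rm sq}&=1+\frac{\tau^2}2-\frac{\tau^4}{12}
+\Big(\frac{647}{15360}-\frac{7C_6}5\Big)\tau^6
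-\Big(\frac{296813}{11059200}-\frac{4973C_6}{3600}\Big)\tau^8\nonumber\\
&\qquad+\Big(\frac{23723921}{1238630400}-\frac{100261C_6}{115200}
-\frac{793C_{10}}{210}\Big)\tau^{10},\label{Fsq}\\
k^{-1/4}F^{\rm tr}&=1+\frac{\tau^2}2-\frac{21\tau^4}{256}
+\Big(\frac{85}{2048}-\frac{3C_6}2\Big)\tau^6
-\Big(\frac{43361}{1638400}-\frac{1209C_6}{800}\Big)\tau^8\nonumber\\
&\qquad+\Big(\frac{1734121}{91750400}-\frac{261C_6}{200}
-\frac{51C_{10}}{70}\Big)\tau^{10},\label{Ftr}\\
k^{-1/4}F^{\rm af}&=-C_6\tau^6+C_6\tau^8-(C_6-C_{10})\tau^{10}.\label{Faf}
\end{align}
\emph{The honeycomb ferromagnet has $F^{\rm hc}=F^{\rm tr}-F^{\rm af}$.}

\medskip
These are exactly the series conjectured in \cite{CGNP}.

\section{The form factor expansion for arbitrary angles}
\label{ff}

We use the following known results.

(a) The function $g_k$ is symmetric and positive, and the dual model on the white
vertices has the correlations $g_{1/k}$ \cite{Ba}; see also \cite{BdTR,CIM}. For
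$k\ne1$ it is continuous in the angles. (Realize it on a periodic tiling with one
family of sides repeating $\alpha_1,\dots,\alpha_{2N}$ and a second family of
fixed direction, and use the Pfaffian (\ref{pf}) below.)

(b) Write $g(12)$ for $g_k(\alpha_1,\alpha_2,\alpha_5,\alpha_6,\dots)$ and so on,
and $g^*$ for $g_{1/k}$. Then \cite{Pe,AP}, \cite[Sec.~3]{CGNP}
\be
k^{-1}s(\alpha_2-\alpha_1)s(\alpha_4-\alpha_3)
\big[g(1234)g(\emptyset)-g(12)g(34)\big]=g^*(14)g^*(23)-g^*(13)g^*(24).
\label{perk}
\ee

(c) Equation (\ref{thm1}) holds for $N=0$ and $N=1$. These cases are the form
factor expansions of $\langle\sigma_{00}^2\rangle$ and
$\langle\sigma_{00}\sigma_{01}\rangle$ on the anisotropic square lattice
\cite{PT,Ya}. They appear in this elliptic form in \cite[Sec.~3.1]{ONGP}, with
$u=4\mathbf K(w+\ell/2)/\ell$.

(d) For an even number of points \cite{PT,IL},
\be
\Pf\big(H(u_i-u_{i'})\big)=\prod_{i<i'}H(u_i-u_{i'}).
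\label{schur}
\ee

Let $\mu$ be a complex measure on a compact real interval, and let
$u_1,\dots,u_4$ be such that $H(w-u_l)$ has no pole there. For
$I\subset\{1,2,3,4\}$ let $\cF_0(I)$ and $\cF_1(I)$ be the sums, over even
$n\ge0$ and over odd $n$, of
\[
\frac1{n!}\int\prod_{i<i'}H(w_i-w_{i'})^2\prod_{i=1}^n
\Big(d\mu(w_i)\prod_{l\in I}H(w_i-u_l)\Big).
\]

\st{Lemma 1} \emph{We have}
\be
H(u_1-u_2)H(u_3-u_4)\big[\cF_0(1234)\cF_0(\emptyset)-\cF_0(12)\cF_0(34)\big]
=\cF_1(13)\cF_1(24)-\cF_1(14)\cF_1(23),
\label{fay}
\ee
\emph{and the same identity holds with $\cF_0$ and $\cF_1$ exchanged.}

\st{Proof} Since $|H|\le1$ on the real line, the series are continuous under weak
convergence of bounded measures. We may therefore take
$\mu=\sum\mu_i\delta_{w_i}$ with finite support.

Let $\psi,\tilde\psi$ be two independent Gaussian Grassmann fields, each with
covariance $H(u-u')$. Let $\{X\}$ be the expectation of
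$X\exp(\ii\sum\mu_i\psi(w_i)\tilde\psi(w_i))$. In the term of order $n$, moving
all $\psi$'s to the left gives the factor $\ii^n(-1)^{n(n-1)/2}$. This is $1$ for
even $n$ and $\ii$ for odd $n$. Writing $\psi_l=\psi(u_l)$ we obtain from
(\ref{schur})
\begin{gather*}
\{1\}=\cF_0(\emptyset),\qquad
\{\psi_1\psi_2\}=\{\tilde\psi_1\tilde\psi_2\}=H(u_1-u_2)\cF_0(12),\qquad
\{\psi_1\tilde\psi_3\}=-\ii\cF_1(13),\\
\{\psi_1\psi_2\tilde\psi_3\tilde\psi_4\}=H(u_1-u_2)H(u_3-u_4)\cF_0(1234).
\end{gather*}
Multiplication by the exponential of a quadratic form preserves Wick's rule, so
\[
\{\psi_1\psi_2\tilde\psi_3\tilde\psi_4\}\{1\}
=\{\psi_1\psi_2\}\{\tilde\psi_3\tilde\psi_4\}
-\{\psi_1\tilde\psi_3\}\{\psi_2\tilde\psi_4\}
+\{\psi_1\tilde\psi_4\}\{\psi_2\tilde\psi_3\}.
\]
This is (\ref{fay}).

Now apply (\ref{fay}) to the measure $H(w-w_0)^{-2}\mu+t\delta_{w_0}$, with $w_0$
generic. Its $\cF_0(I)$ is linear in $t$, and the coefficient of $t$ is
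$\prod_{l\in I}H(w_0-u_l)$ times the $\cF_1(I)$ of $\mu$. The same holds with $0$
and $1$ exchanged. The coefficient of $t^2$ in (\ref{fay}) is thus the exchanged
identity multiplied by $\prod_{l=1}^4H(w_0-u_l)\ne0$. \done

\st{Proof of Theorem 1} Take $u_l=-\ell/2-\ii\alpha_l$ and
$d\mu=\pi^{-1}H'(0)\prod_{l\ge5}H(w-u_l)\,dw$ on $[-\ell/2,\ell/2]$. Then
\[
H(u_1-u_2)H(u_3-u_4)=-s(\alpha_2-\alpha_1)s(\alpha_4-\alpha_3),\qquad
|1-k^{-2}|^{1/2}=k^{-1}|1-k^2|^{1/2}.
\]
Lemma 1 therefore says that the right hand side of (\ref{thm1}) satisfies
(\ref{perk}), both for $k<1$ and for $k>1$. For distinct angles (\ref{perk})
determines $g(1234)$ from functions of fewer angles, because $g(\emptyset)>0$.
Induction on $N$, starting from (c), proves (\ref{thm1}) for distinct angles. The
general case follows by continuity. \done

\section{The expansion for large separation}
\label{large}

In this section we prove Theorem 2. Under an integral over $w_1,\dots,w_n$ we
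give the indeterminates the values $P_{\pm j}=\sum_ie^{\pm jw_i}$, and we put
$\Pi=P_1+P_{-1}$.

\subsection{Exponentiation}

Taking logarithms in (\ref{H}) gives
\begin{gather*}
\log H\big(w+\tfrac\ell2\big)=-\sum_jc_j(e^{jw}+e^{-jw})
\qquad(|\operatorname{Re}w|<\ell/2),\\
\log\frac{H(w)^2}{\tanh^2(w/2)}=-\sum_j\gamma_j(e^{jw}+e^{-jw})
\qquad(|\operatorname{Re}w|<\ell),
\end{gather*}
and $\log2H'(0)=-\sum_j\gamma_j$. Since $c_j=\rho_j|m|/2$, the integrand of
(\ref{thm1}) is exactly
\be
\Delta(w)\,e^{-aP_1-bP_{-1}}\,e^{E}\,\prod_i\frac{dw_i}{2\pi}.
\label{exact}
\ee
We are thus led to the averages
\be
\langle f\rangle={\sum_n}'\frac1{n!}\int_{\mathbb R^n}
f\,\Delta(w)\,e^{-aP_1-bP_{-1}}\prod_i\frac{dw_i}{2\pi},
\qquad\operatorname{Re}a,\ \operatorname{Re}b>0 .
\ee
A common shift of the $w_i$ shows that $\langle1\rangle=\Go(2\sqrt{ab})$.

All our estimates come from $\Delta\le1$ and
\be
\sum_{n\ge1}\frac1{n!}\int_{\mathbb R^n}(x\Pi)^Le^{-cx\Pi}\prod_i\frac{dw_i}{2\pi}
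\le C\big(e^{K_0(cx)/\pi}-1\big)\le C'x^{-1}e^{-cx/2},
\label{bound}
\ee
where $K_0$ is the Bessel function. In particular the $n$th derivative of $\Go$
is $O(x^{-1-n}e^{-cx})$ for some $c>0$.

\subsection{The operators $D_f$}

For $h\ge1$ let $\mathcal L_h$ be the derivation with
$\mathcal L_hP_i=iP_{i+2h}$ for all odd $i$, positive or negative. The
\emph{mirror image} of a formula is obtained by $a\leftrightarrow b$,
$P_i\leftrightarrow P_{-i}$.

\st{Lemma 2} \emph{For every polynomial $f$ in the $P$'s,}
\begin{align}
\langle P_1f\rangle&=-\partial_a\langle f\rangle,\label{w0}\\
a\langle P_{2h+1}f\rangle&=\Big\langle\Big(2\sum_{j<2h}P_jP_{2h-j}+bP_{2h-1}\Big)f
+\mathcal L_hf\Big\rangle,\label{w1}
\end{align}
\emph{and the mirror images of these identities hold as well.}

\st{Proof} The first identity is clear. For the second we integrate
$\sum_i\partial_{w_i}\big(e^{2hw_i}f\Delta e^{-aP_1-bP_{-1}}\big)$ over
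$\mathbb R^n$, which gives zero. With $y_i=e^{w_i}$,
\[
\sum_iy_i^{2h}\,\partial_{w_i}\log\Delta
=\sum_{i<i'}\frac{4y_iy_{i'}(y_i^{2h}-y_{i'}^{2h})}{y_i^2-y_{i'}^2}
=2\sum_{j<2h}P_jP_{2h-j}-2h\sum_iy_i^{2h}.
\]
The last term cancels the derivative of $e^{2hw_i}$. The exponential contributes
$-aP_{2h+1}+bP_{2h-1}$, and $f$ contributes $\mathcal L_hf$. The mirror images
follow from $w\to-w$. \done

Let the \emph{weight} $\wt f$ of a monomial be the sum of the absolute values of
its indices. Each of these identities lowers the weight. Applying them in any
fixed order we therefore obtain an operator $D_f$ with
$\langle f\rangle=D_f\Go$. Give $P_i$ the \emph{spin} $i$, give $a$ and
$\partial_b$ the spin $-1$, and give $b$ and $\partial_a$ the spin $1$. Give
$a,b$ the \emph{degree} $1$ and $\partial_a,\partial_b$ the degree $-1$. By
induction on the weight we have, for a monomial $f$:

(i) Every term of $D_f$ has the spin of $f$, and degree between $-\wt f$ and $0$.

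(ii) If $f\neq1$ then $D_f$ annihilates constants, so that $D_f\Go=D_fG$.

\noindent
By (i), the rotation $a\to e^{\ii\theta}a$, $b\to e^{-\ii\theta}b$ multiplies
$D_f\Go$ by $e^{-\ii\theta\,{\rm spin}(f)}$. Hence (\ref{w0}) and (\ref{w1}) hold
for the functions $D_f\Go$ in the whole punctured plane. Moreover $D_{e_l}\Go$ is
unchanged by a common shift of the angles $\alpha_l$.

\subsection{Proof of Theorem 2}

By the last remark we may assume $|\alpha_l|\le(\pi-\delta)/2$. Then
$\operatorname{Re}a\ge cx$ and $|\zeta_j|\le Cx$.

For $0<y\le1$ and $\cos\alpha>0$ we have
$|(1-ye^{\ii\alpha})/(1+ye^{\ii\alpha})|\le e^{-y\cos\alpha}$. The product
(\ref{H}) therefore gives
\[
|H(w+\tfrac\ell2+\ii\alpha)|\le\exp(-2\sqrt q\cos\alpha\cosh w),\qquad |w|\le\ell/2 .
\]
Also $P_jP_{-j}\ge0$. So the integrand (\ref{exact}), extended by zero outside
the cube, is at most $e^{-cx\Pi}$ in absolute value.

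Put $q_*=1/(4\Pi^2(1+x\Pi))$ and regard $E$ as a function of complex $q$ at fixed
$\zeta_j$. Since $|P_{\pm j}|\le\Pi^j$, it is bounded by a constant for
$|q|\le q_*$. Hence $|e_l|\le Cq_*^{-l}$. We claim that for all
$w\in\mathbb R^n$ the integrand differs from
$\Delta e^{-aP_1-bP_{-1}}\sum_{l<L}q^le_l$ by at most
\be
C_L\,(q/q_*)^L\,e^{-cx\Pi}.
\label{rem}
\ee
If $q\le q_*/2$, then $w$ lies in the cube and (\ref{rem}) is the Taylor
remainder. If $q>q_*/2$, then the integrand and each of the $L$ terms are
separately bounded by (\ref{rem}). We now integrate with (\ref{bound}) and use
$q/x^2\le1/(16r^2)$. This gives (\ref{thm2}). \done

\section{The expansion for small separation}
\label{small}

From now on the lattice is periodic and $m$ is small.

\st{Lemma 3} \emph{There is a $c>0$ with the following property. Let $R\ge1$,
$|\xi-\xi'|\le2R$ and $R^5|m\log|m||\le c$. Then}
\be
\langle\sigma_\xi\sigma_{\xi'}\rangle=
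\sum_{n<Q}\ \sum_{p^2\le n}c_{p,n}(\xi,\xi')\,m^n\log^p|m|
+O\big((R^5|m\log|m||)^Q\big)
\label{inner}
\ee
\emph{for every $Q$, uniformly in $\xi,\xi',R$, with the same coefficients for
both signs of $m$.}

\medskip
For a fixed pair of spins on the square lattice this form was found in
\cite{ONGP}. The essential point for us is that the error is polynomial in $R$.

\subsection{The Pfaffian and its minors}

Put $y_e=\coth K_e$ and $\sigma_e=\sigma_\xi\sigma_{\xi'}$ for a bond
$e=\xi\xi'$. On a torus let $Z(y)$ be the mean of $\prod_e(y_e+\sigma_e)$ over
all spin configurations. Replace each spin by one node for each incident bond.
Let $\bA$ be the antisymmetric matrix with entries $\pm1$ between nodes of the
same spin, and $\pm y_e$ between the two nodes of $e$. After enlarging the unit
cell if necessary, the signs can be chosen periodic so that the following hold
\cite{Ka,MPW,CCK}.

(P1) Every even principal submatrix of the block of one spin has Pfaffian
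$\pm1$. Also $Z(y)=\frac12\sum_{i=1}^4\pm\Pf\bA_i$, where the $\bA_i$ are the
four periodic and antiperiodic versions of $\bA$ and the signs do not depend on
$y$.

(P2) The determinant of the Fourier transform $\bA(\theta,m)$ vanishes, for real
$\theta\in(\mathbb R/2\pi\mathbb Z)^2$ and small real $m$, only at $\theta=0$,
$m=0$. There its Hessian in $\theta$ is definite \cite{Li,CDC,BdTR}.

Join $\xi$ to $\xi'$ by a simple path $\Gamma$ of $O(R)$ bonds. We have
$\sigma_e(y_e+\sigma_e)=y_e(y_e^{-1}+\sigma_e)$. So inserting
$\sigma_\xi\sigma_{\xi'}$ in $Z$ produces the factor $\prod_\Gamma y_e$, and
changes $\bA$ to $\bA+\bY$, where $\bY$ replaces $y_e$ by $1/y_e$ on $\Gamma$.
Let $\bQ$ be the restriction of $\bA^{-1}$ to the nodes of $\Gamma$, and let
$\mathbf D$ be diagonal with entries $(y_e^2-1)^{1/2}$. Then
\be
\langle\sigma_\xi\sigma_{\xi'}\rangle=\pm\Pf\bB,\qquad
\bB=\mathbf D(\bY^{-1}+\bQ)\mathbf D,
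\label{pf}
\ee
as in \cite{MPW}. Indeed, on the torus $\Pf\bB$ formed with $\bA_i$ is
$\pm\prod_\Gamma y_e\,\Pf(\bA_i+\bY)/\Pf\bA_i$. For $m\ne0$ all four inverses
converge, by (P2), to the Fourier integral of $\bA(\theta,m)^{-1}$. The weights
$\pm\Pf\bA_i/2Z$ are bounded and sum to one, and (\ref{pf}) follows.

Let a superscript $(S)$ denote deletion of the rows and columns in a set $S$ of
even size. We claim that
\be
|\Pf\bB^{(S)}|\le 2C^{|S|}.
\label{minor}
\ee
Let $\Gamma'$ consist of the bonds of $\Gamma$ with no node in $S$, and let
$\bY'$ be the corresponding part of $\bY$. Let $S'$ consist of the nodes outside
$S$ whose partner on the same bond is in $S$. Jacobi's identity for
complementary minors gives on the torus
\[
|\Pf\bB^{(S)}|=\prod_{v\in S'}\mathbf D_{vv}\ \prod_{e\in\Gamma'}y_e\
\frac{|\Pf(\bA_i+\bY')^{(S')}|}{|\Pf\bA_i|}.
\]
Expand the numerator in the bond entries, whose absolute values we call $y_e'$.
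By (P1) each term is $\pm\prod_{e\notin\omega}y_e'$, where $\omega$ is a subgraph
whose set $V$ of odd vertices is fixed by $S'$. So the numerator is at most the
mean of $\prod_{V}\sigma\,\prod_e(y_e'+\sigma_e)$. After multiplication by
$\prod_{\Gamma'}y_e$ this is $Z$ times a spin correlation, and so is at most $Z$.
For at least one $i$ we have $|\Pf\bA_i|\ge Z/2$. Passing to the infinite lattice
proves (\ref{minor}) for $m\ne0$.

\subsection{The logarithms}

The determinant of $\bA(\theta,m)$ is even in $\theta$, and at $\theta=0$ it
equals $\mu(m)^2$ with $\mu=\Pf\bA(0,m)$. By (P2), $\mu$ has a zero of finite
order at $m=0$. The analytic Morse lemma gives coordinates $X(\theta,m)$ near
$\theta=0$ in which the determinant is $\mu^2+X_1^2+X_2^2$.

For a small fixed $u_1$, the region $X_1^2+X_2^2\le u_1$ contributes to $\bQ$ the
amount
\be
\int_0^{u_1}\frac{\Omega(u)\,du}{\mu^2+u},\qquad
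\Omega(u)=\int_0^{2\pi}\bW(\sqrt u\cos\varphi,\sqrt u\sin\varphi,m)\,d\varphi .
\label{dos}
\ee
The entry of $\bW$ for two nodes in the cells $\mathbf n,\mathbf n'$ is the
corresponding entry of the adjugate of $\bA(\theta,m)$, times
$e^{\ii\theta\cdot(\mathbf n-\mathbf n')}$, times a common analytic scalar. The
matrix $\bA(0,0)$ is singular, antisymmetric and of even order, so its corank is
at least two. Hence $\bW$ vanishes at the origin. On the surface
$\mu^2+X_1^2+X_2^2=0$ it has rank at most one.

Let $m$ be complex with $|m|\le c'/R$. The function $\Omega$ is analytic in $u$
and $m$. Its entries are bounded for real $u\in[0,u_1]$ and for complex
$|u|\le cR^{-2}$, since in both cases $\operatorname{Im}\theta=O(1/R)$. We write
(\ref{dos}) as
\[
\int_0^{u_1}\frac{\Omega(u)-\Omega(-\mu^2)}{u+\mu^2}\,du
+\Omega(-\mu^2)\log\frac{u_1+\mu^2}{\mu^2}.
\]
The first term is analytic in $m$, and it is $O(R^2)$ if $c'$ is small. The rest
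of the $\theta$ torus gives a bounded analytic function, because the determinant
is bounded away from zero there and the boundary depends analytically on $m$.
Consequently
\be
\bB=\bB_0(m)+\bB_1(m)\log|m|,\qquad
\bB_1={\rm const}\cdot\mathbf D\,\Omega(-\mu^2)\,\mathbf D,\qquad \bB_1(0)=0,
\ee
where $\bB_0,\bB_1$ are analytic with entries $O(R^2)$ for $|m|\le c'/R$. By
continuity, (\ref{minor}) holds for $\bB_0(0)$.

Now treat $m'=m\log|m|$ as an independent complex variable. The matrix
$\bB_0(m)+m'\bB_1(m)/m$ has order $O(R)$, and differs from $\bB_0(0)$ by a matrix
$\mathbf E$ with entries $O(R^3(|m|+|m'|))$. Expanding in $\mathbf E$ and using
(\ref{minor}), its Pfaffian is at most
\[
2\exp\Big(C^2\sum|\mathbf E_{vv'}|\Big)=2\exp O\big(R^5(|m|+|m'|)\big).
\]
Cauchy's estimates in the polydisc of radius $cR^{-5}$ give (\ref{inner}), except
for the restriction $p^2\le n$.

The coefficient of $\log^p|m|$ in $\Pf\bB$ is a combination of the Pfaffians of
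the $2p\times2p$ principal submatrices of $\bB_1$. It therefore suffices to show
that the $2p\times2p$ minors of $\Omega(-\mu^2)$ are $O(m^{2p^2})$. Substitute
\[
m=\beta\beta',\qquad X_1+\ii X_2=\ii\beta^2\mu/m,\qquad
X_1-\ii X_2=\ii\beta'^2\mu/m .
\]
Then $\bW$ becomes an even matrix of rank at most one over the ring of convergent
power series in $\beta,\beta'$. We may assume that it is not zero. The ring has
unique factorization, so $\bW=\mathbf u\mathbf v^T$, where $\mathbf u$ has
coprime entries and is unique up to a unit. Thus
$\mathbf u(-\beta,-\beta')=U\mathbf u(\beta,\beta')$ for a unit $U$ with
$U(0)=\pm1$. Multiplying $\mathbf u$ by the unit $1+U(0)U$ makes it even or odd,
and $\mathbf v$ then has the same parity.

The contour in $\Omega(-\mu^2)$ is $\beta=\sqrt m\,e^{\ii\varphi/2}$,
$\beta'=\sqrt m\,e^{-\ii\varphi/2}$. The coefficients $\mathbf u_n,\mathbf v_n$ of
$e^{\ii n\varphi/2}$ are $O(m^{|n|/2})$, and
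\[
\Omega(-\mu^2)=2\pi\sum_n\mathbf u_n\mathbf v_{-n}^T,
\]
where all $n$ have the same parity. A term with $n=0$ is $O(m)$ because $\bW$
vanishes at the origin. So the orders of these rank one terms are at least
$1,1,3,3,5,5,\dots$ or $1,2,2,4,4,\dots$. In either case the first $2p$ of them
add up to at least $2p^2$. The Cauchy--Binet formula completes the proof of
Lemma 3. \done

\section{The expansion of the susceptibility}
\label{susc}

The regions of validity of (\ref{thm2}) and (\ref{inner}) overlap when $r$ is a
small negative power of $|m|$. We use this overlap to prove Theorem 3.

Let $V_Q$ be the span of the functions $m^n\log^p|m|$ with $n<Q$ and $p^2\le n$.
We say that a function of real $m\ne0$ is \emph{of type $B$} if it has an
asymptotic expansion in these functions as $m\to0$. This property is preserved
under multiplication by an analytic function and under the change of variable
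$m\to\tau$.

\st{Lemma 4} \emph{Suppose that for each $N$ there is a $Q$ such that, for all
small $\lambda>0$, some $v_\lambda\in V_Q$ satisfies $f-v_\lambda=O(\lambda^N)$
on $\lambda\le|m|\le4\lambda$. Then $f$ is of type $B$.}

\st{Proof} We have $v_\lambda-v_{\lambda/2}=O(\lambda^N)$ on
$\lambda\le|m|\le2\lambda$. The space $V_Q$ is finite dimensional and invariant
under dilations. Rescaling by $\lambda$ shows that the coefficient of
$m^n\log^p|m|$ in this difference is $O(\lambda^{N-n}|\log\lambda|^Q)$. Now sum
over $\lambda=2^{-i}$. The coefficients of $v_\lambda$ with $n<N$ converge, with
an error of the same order. Those with $n\ge N$ are
$O(\lambda^{N-n}|\log\lambda|^{Q+1})$. Hence $f=v+O(|m|^{N-1})$ for some
$v\in V_N$. \done

It is convenient to use
\[
\tilde g=|m|^{1/4}|1-k^2|^{-1/4}\langle\sigma_\xi\sigma_{\xi'}\rangle .
\]
The prefactor is analytic and nonzero at $m=0$, so $\tilde g$ also has an
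expansion (\ref{inner}).

\subsection{The scaling function at small $x$}

\st{Lemma 5} \emph{There are numbers $t_{p,n}$ such that, as $x\to0$,}
\be
G_\pm(x)\sim x^{-1/4}\sum_{n\ge0}\sum_{p^2\le n}t_{p,n}(\pm x)^n\log^px .
\label{Gs}
\ee
\emph{This expansion may be differentiated term by term.}

\medskip
Its first terms are well known \cite{WMTB}.

\st{Proof} Put $f(y)=|y|^{1/4}G_{\operatorname{sgn}y}(|y|)$, and let
$\lambda\le|y|\le4\lambda$. Take two spins at distance $r$ in a row of the square
lattice, and set $m=y/r$. Each $\zeta_j$ is then a fixed multiple of $|y|$, and
$q$ is an analytic function of $m^2$. Theorem 2 gives
\[
r^{1/4}\tilde g=f(y)+\sum_{1\le l<L}r^{-2l}f_l(y)+O(r^{-2L}\lambda^{-1}),
\]
with $f_l$ independent of $r$. Use this for $r=r_0,2r_0,\dots,2^{L-1}r_0$, where
$r_0$ is of order $\lambda^{-1/8}$. A fixed linear combination of the $L$
equations eliminates the $f_l$ and yields $f(y)$ up to $O(\lambda^{L/4-1})$. By
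Lemma 3 each left hand side is within $O(r_0^{1/4}(\lambda^{1/2}|\log\lambda|)^Q)$
of an element of $V_Q$ in the variable $y$. Lemma 4 now gives (\ref{Gs}).

The remainder in (\ref{Gs}) can be made smaller than any power of $x$. By
(\ref{bound}) its $n$th derivative is $O(x^{-1-n})$, wherever the series is
truncated. The usual interpolation inequalities on the intervals $[x,2x]$ then
show that the derivatives of the remainder can also be made smaller than any
power. \done

Lemma 5 provides the continuations in (\ref{Lam}). All exponents in (\ref{Gs})
are nonintegral. So by (ii), $\Lambda_\nu[a^ib^{i'}f]$ is regular at $\nu=0$ for
all integers $i,i'$ and all monomials $f\ne1$. The function
$J(\nu)=\Lambda_\nu[1]$ is regular at the integers, except for a pole coming from
the constant $-\eta$ in $\Go$:
\be
\lim_{\nu\to0}\nu J(\nu-1)=-4\pi\eta,\qquad J(-n)=2\pi\,4^nM_n\quad(n\ne1).
\label{pole}
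\ee
The functional $\Lambda_\nu$ vanishes on monomials of nonzero spin, is invariant
under the mirror map, and respects (\ref{w1}). Integration by parts at large
$\operatorname{Re}\nu$ turns (\ref{w0}) into
\be
\Lambda_\nu[a^ib^{i'}P_1f]=(i+\nu)\,\Lambda_\nu[a^{i-1}b^{i'}f].
\label{parts}
\ee
When $i,i'\ge0$ no pole occurs in (\ref{parts}), and we may put $\nu=0$.

\subsection{Summation over the lattice}

Fix $\xi$, and let $\xi'$ run over one coset of the period lattice, of density
$\varrho_0$. Let $\psi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$
on $[2,\infty)$. For $\lambda\le|m|\le4\lambda$ we take $R=\lambda^{-1/10}$, and
split
\[
\sum_{\xi'}\big(\tilde g-\eta|m|^{1/4}\big)=\Sigma_{\rm in}+\Sigma_{\rm out}
\]
by inserting $\psi(r/R)$ and $1-\psi(r/R)$. We call an error \emph{negligible} if
it is $O(\lambda^N)$ for any prescribed $N$, once the orders of truncation are
large enough.

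By Lemma 3 and Poisson summation, up to a negligible error,
\be
\Sigma_{\rm in}=v_\lambda-\eta\varrho_0|m|^{1/4}R^2\int\psi(x)\,d^2x,\qquad
v_\lambda\in V_Q .
\label{in}
\ee

In $\Sigma_{\rm out}$ we use Theorem 2. It applies with a fixed $\delta$, since
the sides have only finitely many directions. The sum of its errors is
$O(|m|^{-1}R^{1-2L})$, which is negligible. By (\ref{z}),
\be
\zeta_j=A_ja+A_j'b+\tfrac12|m|\big(p_j(\xi')-p_j(\xi)\big),
\label{zeta}
\ee
and the last bracket is constant on the coset. So $\sum_{l<L}q^lD_{e_l}\Go$ is a
finite sum of terms
\[
|m|^n\,\Theta(m^2)\,\mathcal G,\qquad \mathcal G=a^ib^{i'}D_f\Go,
\]
with $\Theta$ analytic. From (\ref{E}) we see that $n\ge\wt f-i-i'$, and that $n$
has the parity of the spin of $a^ib^{i'}f$. By (i), every term of
$a^ib^{i'}D_f$ has degree $d\ge-n$.

Each derivative of $(1-\psi(r/R))\mathcal G$ with respect to $\xi'$ gains a
factor $O(1/R)$, by (\ref{bound}). Poisson summation therefore replaces its sum,
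with a negligible error, by
\[
\frac{\varrho_0}{m^2}\int\big(1-\psi(x/y)\big)\,\mathcal G\,d^2x,\qquad y=|m|R .
\]
This vanishes unless the spin is zero, and then $n$ and all the degrees $d$ are
even. Since $y=O(\lambda^{9/10})$, we may expand with Lemma 5. The integral equals
$\Lambda[a^ib^{i'}f]$, plus a series of terms
\be
{\rm const}\cdot(\pm1)^{n'}\,y^{7/4+d+n'}\log^py,\qquad p^2\le n',
\label{terms}
\ee
whose constants are the same on both sides of $T_c$. For the leading term
$\mathcal G=\Go$ there is the additional contribution $\eta y^2\int\psi\,d^2x$,
which cancels the second term of (\ref{in}).

After multiplication by $|m|^{1/4+n-2}$, the term (\ref{terms}) becomes a function
of $R$ times $m^{n+d+n'}\log^p(|m|R)$. Here we used that $n+d$ is even. Since
also $n+d\ge0$, we have $p^2\le n+d+n'$. Thus these terms, with $\Theta$
expanded, add up to an element of some $V_Q$ and a negligible error.

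It remains to add the values $\Lambda[a^ib^{i'}f]$. Averaging the dependence of
$e^E$ on the last term of (\ref{zeta}) over $\xi$ and $\xi'$, with weights
$\epsilon(\xi)\epsilon(\xi')$, produces $W(P)W(-P)$. We conclude that for any $N$
the function
\[
|m|^{1/4}|1-k^2|^{-1/4}\chi-\varrho\,|m|^{-7/4}\Lambda[1]\,\cS(q),
\]
with $\cS$ truncated at a high enough order, is within $O(\lambda^N)$ of an
element of $V_Q$ on $\lambda\le|m|\le4\lambda$. By Borel's lemma we may realize
$\cS$ on each side of $T_c$ by a smooth function of $q$. Lemma 4 then shows that
the difference is of type $B$. Since
$|1-k^2|=4k|\tau|(1+\tau^2)^{1/2}$, this proves (\ref{form}) and (\ref{thm3}).

\subsection{The universal constants}

Every monomial $a^ib^{i'}f$ in the coefficient of $q^l$ in $W(P)W(-P)e^{E_0}$
satisfies
\be
i,i'\ge0,\qquad i+i'\le\#\{\text{factors of }f\},\qquad \wt f-i-i'\le2l .
\label{inv}
\ee
Only those of spin zero contribute to $\cS$, and they occur with integer $l$. If
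$f$ contains $P_{\pm1}$, we apply (\ref{parts}) or its mirror image. If $i>0$ and
$f$ contains $P_j$ with $j\ge3$, we apply (\ref{w1}), and likewise in the mirror
case. These steps lower the weight, preserve (\ref{inv}) and the spin, and do not
depend on the side of $T_c$.

Suppose no step is possible and $i>0$. Then $f$ has no positive index, and spin
zero forces $i'\ge i>0$. So $f$ has no negative index either, which contradicts
(\ref{inv}). Hence $i=0$, and similarly $i'=0$. What remains is one of the
monomials in (\ref{U}).

For such a monomial $f\neq1$, property (i) and integration by parts give
\[
\Lambda_\nu[f]=\sum_{0\le n\le|\lambda|}\pi_n(\nu)J(\nu-n),
\]
with polynomials $\pi_n\in\mathbb Q[\nu]$ which are the same on both sides of
$T_c$. Regularity at $\nu=0$ for $T<T_c$ forces $\pi_1(0)=0$. The last assertion
of Theorem 3 now follows from (\ref{pole}). \done

\section{The square, triangular and honeycomb lattices}
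\label{three}

We abbreviate $[f]=\Lambda[f]/\Lambda[1]$, and put $u=[P_3P_{-3}]$ and
$v=[P_5P_{-5}]$.

\subsection{Evaluation of $u$ and $v$}

Let $R_1(\nu)=\Lambda_\nu[b^3P_{-3}]$, $R_2(\nu)=\Lambda_\nu[b^5P_{-5}]$ and
$R_3(\nu)=\Lambda_\nu[b^2P_3P_{-5}]$. One application of (\ref{w1}) or its mirror
image, followed by (\ref{parts}), gives each of
\begin{align*}
R_1(\nu)&=2(\nu+1)(\nu+2)J(\nu)+(\nu+2)J(\nu+1),\\
R_2(\nu)&=4(\nu+4)R_1(\nu)+R_1(\nu+1),\\
R_3(\nu)&=2(\nu-1)(\nu-2)R_2(\nu-3)+(\nu-1)R_2(\nu-2)-5R_1(\nu-1),\\
\Lambda_\nu[P_3P_{-3}]&=2(\nu-1)(\nu-2)R_1(\nu-3)+(\nu-1)R_1(\nu-2)-3\nu J(\nu-1),\\
\Lambda_\nu[P_5P_{-5}]&=4(\nu-1)R_3(\nu-2)+R_3(\nu-1)-5\nu J(\nu-1).
\end{align*}
We let $\nu\to0$ and use (\ref{pole}), which in particular gives
$R_1(-2)=-4\pi\eta$. The result is
\begin{align*}
\Lambda[P_3P_{-3}]&=16J(-3)-4J(-2)+16\pi\eta,\\
\Lambda[P_5P_{-5}]&=9216J(-5)-2304J(-4)+336J(-3)-36J(-2)+48\pi\eta .
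\end{align*}
Comparing with (\ref{C}) we have
\be
u=4608\,C_6,\qquad v=1966080\,\big(C_{10}-\tfrac3{32}C_6\big).
\label{uv}
\ee

\subsection{Reduction of the remaining monomials}

The cases of (\ref{w1}) which we need are
\begin{gather*}
aP_3f\equiv(2P_1^2+bP_1)f+\mathcal L_1f,\qquad
aP_5f\equiv(4P_1P_3+bP_3)f+\mathcal L_2f,\\
aP_7f\equiv(4P_1P_5+2P_3^2+bP_5)f+\mathcal L_3f .
\end{gather*}
In each entry below, apply one of these to the first $P$. Then use (\ref{parts}),
mirror symmetry and the earlier entries, reading across the rows.
\be
\begin{aligned}
[abP_3P_{-3}]&=-3,& [a^2P_5P_{-3}]&=4u-6,\\
[abP_5P_{-5}]&=4u-11,& [aP_3^2P_{-5}]&=3v-5u,\\
[a^3P_3^2P_{-3}]&=16u-24,& [ab^2P_5P_{-3}^2]&=16u-24,\\
[a^2b^2P_3^2P_{-3}^2]&=64u-60,& [abP_3^2P_{-3}^2]&=9v-21u,\\
[a^2P_7P_{-5}]&=10v-6u-16,& [a^2bP_7P_{-3}^2]&=30v-46u-6,\\
[a^3P_3P_5P_{-5}]&=54v-42u-72,\qquad& [ab^3P_3^2P_{-3}P_{-5}]&=162v-242u-42 .
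\end{aligned}
\label{table}
\ee
For example, the second entry is
$[4aP_1P_3P_{-3}]+[abP_3P_{-3}]-3[aP_1]=4u-3-3$.

\subsection{The series}

From here on $O(q^6)$ terms are omitted.

On the square lattice we take $e^{4\ii\alpha}=-1$ for all sides. Then $W=1$ and
$\zeta_3=-b$, $\zeta_5=-a$, $\zeta_7=b$. Collecting the terms of spin zero in
$e^{E_0}$, and removing $P_{\pm1}$ by (\ref{parts}), we get
\begin{align*}
\cS^{\rm sq}={}&1+\rho_3^2[abP_3P_{-3}]+2\rho_3\rho_5[a^2P_5P_{-3}]
+\rho_5^2[abP_5P_{-5}]+\tfrac14\rho_3^4[a^2b^2P_3^2P_{-3}^2]\\
&+\rho_3^3\rho_5[ab^3P_3^2P_{-3}P_{-5}]-\rho_3^2\rho_7[a^2bP_7P_{-3}^2]
-(\gamma_1\rho_3^4+\gamma_3\rho_3^2)[abP_3^2P_{-3}^2]\\
&-(\gamma_1\rho_3^2+\gamma_3)u-(\gamma_1\rho_5^2+\gamma_5)v\\
={}&1-\frac{q^2}3-\frac{6+56u}{45}\,q^3+\frac{1299-536u}{2025}\,q^4
-\frac{876-35564u+28548v}{14175}\,q^5 .
\end{align*}

On the triangular and honeycomb lattices we take $e^{6\ii\alpha}=1$. Then
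$\zeta_5=b$ and $\zeta_7=a$. If $3$ divides $j$, then $z_j$ vanishes on the
triangular lattice and equals $\pm1$ on the two sublattices of the dual
honeycomb. Hence $E_0$ is the same for both lattices. With
$\Psi=\sum_{3|j}c_j(P_j+P_{-j})$, the factor $W(P)W(-P)$ is $1$ for the
triangular lattice, $\cosh^2\Psi$ for the honeycomb ferromagnet, and
$-\sinh^2\Psi$ for the honeycomb antiferromagnet. This gives
$\cS^{\rm hc}=\cS^{\rm tr}-\cS^{\rm af}$ to all orders, and
\begin{align*}
\cS^{\rm tr}&=1+\rho_5^2[abP_5P_{-5}]+2\rho_5\rho_7[a^2P_7P_{-5}]
-\gamma_3u-(\gamma_1\rho_5^2+\gamma_5)v\\
&=1-\frac{4u}3\,q^3+\frac{4u-11}{25}\,q^4-\frac{6+116u+68v}{175}\,q^5,\\
\cS^{\rm af}&=-2c_3^2\big(u-\rho_5[aP_3^2P_{-5}]\big)
=-\frac{8u}9\,q^3-\Big(\frac{8u}9-\frac{8v}{15}\Big)q^5 .
\end{align*}

To pass from $q$ to $\tau$, put $t=\tau^2/16$. By Landen's transformation $-q$ is
the nome belonging to the parameter $-\tau^2$. The classical series for the nome
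gives
\[
q=t-8t^2+84t^3-992t^4+12514t^5-164688t^6+\cdots .
\]
With $m^2=16q/(1-q)^2$, the factor $\Xi=(1+\tau^2)^{1/8}\tau^2/m^2$ in
(\ref{thm3}) satisfies, up to $O(t^6)$,
\begin{gather*}
\Xi=1+8t-21t^2+170t^3-1734t^4+19808t^5,\qquad
\Xi q^2=t^2-8t^3+83t^4-966t^5,\\
\Xi q^3=t^3-16t^4+231t^5,\qquad \Xi q^4=t^4-24t^5,\qquad \Xi q^5=t^5 .
\end{gather*}
Substituting these and (\ref{uv}) gives (\ref{Fsq})--(\ref{Faf}). This proves
Theorem 4. \done

On a general lattice with $\epsilon=1$ we have $W(P)W(-P)=1+O(q^3)$. Through
order $q^2$ the only contribution to $\cS-1$ is
$\rho_3^2(|A_3|^2+|A_3'|^2)[abP_3P_{-3}]$, which gives (\ref{four}).

\section{Discussion}
\label{dis}

We have made two checks which are not part of the proofs. On the diagonal of the
square lattice, as $x\to0$, the term $l=1$ of (\ref{thm2}) gives the known
relative correction $-1/(64N^2)$ to the critical correlation
$\langle\sigma_{00}\sigma_{NN}\rangle$ \cite{MW}. A rough evaluation of
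(\ref{C}), using the short distance series of $G$ for small $x$ and its leading
form factor for large $x$, gives $C_{6+}\approx0.118$, $C_{6-}\approx4.55$,
$C_{10+}\approx0.0123$ and $C_{10-}\approx0.464$, in agreement with (\ref{num}).

The nonempty partitions in (\ref{U}) begin with $(3)$, $(5)$, $(3,3)$ and $(7)$.
New constants can thus enter at the orders $\tau^6,\tau^{10},\tau^{12},\tau^{14}$,
but not at $\tau^8$. This is the pattern which \cite{CGNP} associated with the
quasi-primary descendants of the spin field. The three lattices share the same
constants because in (\ref{exact}) the lattice enters only through the numbers
$\zeta_j$.

Our expansions are asymptotic, and we make no claim about their convergence. We
have not evaluated the coefficients of $B$, and we have not shown that the
constants $U_{\lambda\lambda'}$ are irrational or independent. Section
\ref{small} uses only (P1) and (P2), whereas Sec.~\ref{ff} depends on
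$Z$-invariance. Whether the same constants govern every periodic planar Ising
ferromagnet is a question which we leave open.

\end{document}
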